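# Smooth projective fourfolds for which triviality of the automorphism group is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Poonen proved that one cannot decide whether some automorphism of a variety moves a given point into a given subvariety. He left open whether one can decide if a variety has a nontrivial automorphism at all. We show that one cannot, even for smooth projective varieties over the algebraic numbers of any fixed dimension at least four. Our examples are blow-ups of a single product of two K3 surfaces, and their automorphism groups are trivial or infinite cyclic.

## 1. Introduction

Let $k\subset\mathbb C$ be the field of algebraic numbers. Varieties are defined over $k$ unless stated otherwise, and a projective variety is given to an algorithm by homogeneous equations. We fix a recursively enumerable set $\Omega\subset\mathbb N$ which is not recursive, for instance the halting set.

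For a variety $V$, we write $\operatorname{Aut}(V)$ for the automorphism group of $V_{\mathbb C}$, and $\operatorname{Aut}(V,Z)$ for the subgroup preserving a closed subset $Z$.

Is there an algorithm which decides whether a given variety has a nontrivial automorphism? This question appears in Poonen's survey [Po14] (see also [Po11]). Theorem 1.1 and Corollary 1.2 answer it in the negative.

**Theorem 1.1.** *There are K3 surfaces $S_1,S_2$ and a computable sequence of smooth projective fourfolds $X_n$ ($n\in\mathbb N$), each the blow-up of $S_1\times S_2$ along two disjoint smooth rational curves, such that:*

1. *if $n\notin\Omega$, then $\operatorname{Aut}(X_n)$ is trivial;*
2. *if $n\in\Omega$, then $\operatorname{Aut}(X_n)$ is infinite cyclic, generated by an automorphism of positive entropy.*

**Corollary 1.2.** *Fix an integer $d\ge4$. For smooth projective varieties $X$ of dimension $d$ over $k$, each of the following properties is undecidable: $\operatorname{Aut}(X)$ is trivial; $\operatorname{Aut}(X)$ is finite; $X$ has an automorphism of positive entropy.*

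**Remark 1.3.**

1. All the automorphisms of $X_n$ are defined over $k$, so the results also hold for automorphisms over $k$.
2. The $X_n$ are fibers of one smooth family parametrized by $\mathrm{PGL}_2$.
3. We make no claim in dimensions two and three.

Theorem 1.1 rests on the following realization theorem. Let $F$ be the free group on $a,b$, and let $m\ge3$ be odd. Define $\sigma:F\to\mathbb Z/m$ by $\sigma(a)=\sigma(b)=1$, and put $H=\operatorname{Ker}\sigma$. This group is freely generated by $a^m$ and the elements $a^iba^{-i-1}$ ($0\le i<m$).

**Theorem 1.4.** *Let $\varphi:H\to F$ be a homomorphism with $\varphi(a^m)=1$. There are K3 surfaces $S_1,S_2$ with the following property. From $u\in F$ one can compute a blow-up $X(u)$ of $S_1\times S_2$ along two disjoint smooth rational curves such that*
$$\operatorname{Aut}(X(u))\simeq H_u:=\{w\in H\mid w=u\,\varphi(w)\,u^{-1}\}.$$

The closest earlier result is that of Poonen [Po11] mentioned in the abstract. There the condition imposed on an automorphism does not define a subgroup. Subgroups of $\mathrm{GL}_n(\mathbb Z)$ defined by algebraic conditions are computable [GS80], so a different source of undecidability is needed.

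The method of cutting down an automorphism group by blowing up, and of reading the result from the action on a rational curve, is due to Lesieutre [Le18]. Dinh–Oguiso [DO19] and Oguiso [Og20] developed it for K3 surfaces. Those papers produce non-finitely generated groups, for which it suffices to understand a quotient. Here we must determine the whole group. The two new ingredients are Proposition 2.2, which prescribes the actions on two curves of one K3 surface, and Lemma 2.6, which encodes $\varphi$ in four representations of $F$.

Deciding whether $H_u$ is trivial is a form of the Post correspondence problem for free groups. We treat it with the graph of Goldstein–Turner [GT86] and a cyclic tag system ([CM64], [Co04]). I recall this combination from a recent preprint of A. Carvalho on that problem, for which I have no precise reference. No novelty is claimed for this step, and we prove what we need in full.

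To obtain surfaces over $k$, we use the following theorem of André ([An96]; see also [MP12, Theorem 1.1]).

**Theorem 1.5.** *A smooth projective family over an irreducible $k$-variety has a fiber over a $k$-point with the same Picard number as the geometric generic fiber.*

Theorem 1.4 is proved in Section 2, Theorem 1.1 in Section 3, and Corollary 1.2 in Section 4.

## 2. Proof of Theorem 1.4

We first construct K3 surfaces from representations in $\mathrm{PGL}_2$, and then choose the representations. Let
$$W=\langle s_1,s_2,s_3\mid s_1^2=s_2^2=s_3^2=1\rangle .$$
We identify $F$ with the subgroup of words of even length, by $a=s_1s_2$ and $b=s_2s_3$.

**Definition 2.1.** A homomorphism $\rho:W\to\mathrm{PGL}_2(k)$ is *admissible* if the $\rho(s_i)$ are represented by matrices $J_1,J_2,J_3$ which form a basis of $\mathfrak{sl}_2(k)$.

**Proposition 2.2.** *Let $\rho,\rho'$ be admissible. There is a K3 surface $S$ with disjoint smooth rational curves $C,C'$, each identified with $\mathbb P^1$, such that $\operatorname{Aut}(S,C\cup C')=W$. This group acts on $C$ by $\rho$ and on $C'$ by $\rho'$.*

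Let $J_i,J_i'$ be the corresponding matrices. For $x=(x_1,x_2,x_3)$, put
$$q(x)=\det\Big(\sum x_iJ_i\Big),\qquad q'(x)=\det\Big(\sum x_iJ'_i\Big),\qquad \tilde q(x)=q'(x_2x_3,x_1x_3,x_1x_2).$$
The forms $q,q'$ are nondegenerate, and their diagonal coefficients $q_{ii},q'_{ii}$ are nonzero. We identify the conic $q=0$ with $\mathbb P^1$ by sending a nilpotent matrix to its kernel. Conjugation by $J_i$ is minus the reflection in $J_i$. Hence the $q$-reflection which changes only $x_i$ acts on the conic by $\rho(s_i)$. The same holds for $q'$ and $\rho'$.

Let $\Sigma$ be the blow-up of $\mathbb P^2$ at the three coordinate points. The space $\mathcal L=H^0(\Sigma,-K_\Sigma)$ consists of the cubic forms without terms $x_i^3$, and has dimension seven.

Let $R,R'\subset\Sigma$ be the strict transforms of $q=0$ and $\tilde q=0$. They are smooth and irreducible. They do not meet on the toric boundary: $R$ meets it only in the interiors of three alternate sides of the hexagon, and $R'$ only in the interiors of the other three. Rescaling the $J_i'$ translates $R'$ by an element of the torus. So we can arrange that $R$ and $R'$ meet transversally.

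For $\ell\in\mathcal L$, let $\bar S_\ell\subset(\mathbb P^1)^3$ be the surface of degree $(2,2,2)$ given by
$$q(x)+\ell(x)+\tilde q(x)=0. \tag{2.1}$$
Put $o=(0,0,0)$ and $o'=(\infty,\infty,\infty)$. The inversion of all three coordinates preserves the shape of (2.1) and exchanges the roles of $q$ and $q'$.

**Lemma 2.3.** *For general $\ell$, the following hold.*

1. *The only singularities of $\bar S_\ell$ are nodes at $o$ and $o'$.*
2. *The three projections $\bar S_\ell\to(\mathbb P^1)^2$ are finite.*
3. *No nontrivial automorphism of $(\mathbb P^1)^3$ preserves $\bar S_\ell$.*

*Proof.* (1) The tangent cones at $o,o'$ are $q=0$ and $q'=0$, so these points are nodes. If a point has at most one coordinate $0$ and at most one coordinate $\infty$, then some section $x_i^2x_j\in\mathcal L$ does not vanish there. On the line $x_2=x_3=0$, the equation is $q_{11}x_1^2=0$. By symmetry, $o$ and $o'$ are the only base points, and Bertini's theorem applies.

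(2) Consider the line $x_2=c_2$, $x_3=c_3$. If $c_2,c_3\ne0,\infty$, then $\mathcal L$ surjects onto the polynomials of degree at most two in $x_1$. Containing the line is then three conditions on $\ell$, while the line has two parameters. If $c_2=0$ and $c_3\ne0$, the coefficient of $x_1^0$ is the section $q_{33}x_3^2$, which does not vanish at $c_3$. If $c_2=c_3=0$, the coefficient of $x_1^2$ is nonzero. The other cases are symmetric.

(3) Such an automorphism preserves $\{o,o'\}$. So it is composed of a scaling of the coordinates, a permutation, and possibly the inversion. It must multiply the sections $q+\tilde q$ and $\ell$ by the same scalar. The maps of this form which rescale $q+\tilde q$ form a finite group, since all the monomials $x_i^2$ and $x_i^2x_j^2$ occur in $q+\tilde q$.

Suppose that an element of this finite group preserves $\bar S_\ell$ for every $\ell$. It acts trivially on $\Sigma$, so it is a homothety $x\mapsto tx$. Comparing degrees two and three gives $t=1$. Thus each nontrivial element preserves $\bar S_\ell$ only for $\ell$ in a proper subspace. ∎

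For general $\ell$, the minimal resolution $S_\ell$ of $\bar S_\ell$ is therefore a K3 surface. Let $C,C'$ be the curves over $o,o'$, and let $h_i$ be the class of a fiber of $x_i$. Then $h_i^2=0$, $h_i\cdot h_j=2$ for $i\ne j$, and $h_i\cdot C=h_i\cdot C'=0$.

**Lemma 2.4.** *For very general $\ell\in\mathcal L_{\mathbb C}$, the Picard number of $S_\ell$ is five.*

*Proof.* Substitute $tx$ for $x$ in (2.1) and take the discriminant in $t$. This shows that $S_\ell$ is birational to the double cover of $\Sigma$ branched along
$$B_\ell=\{\ell^2=4q\tilde q\}\in|-2K_\Sigma| .$$
Let $\mathcal U\subset\mathcal L_{\mathbb C}$ be the locus where $B_\ell$ is smooth. Over $\mathcal U$, the double covers form a family of K3 surfaces whose general member is isomorphic to $S_\ell$. We study its monodromy.

The curve $B_\ell$ is never singular at a point lying on exactly one of $R,R'$. It is singular at $p\in R\cap R'$ exactly when $\ell(p)=0$. To treat the remaining points, embed the total space of $-K_\Sigma$ in $\mathbb P^7$, as the cone over $\Sigma\subset\mathbb P^6$ minus its vertex. Then $B_\ell$ is the hyperplane section $w=\ell$ of the irreducible surface $Y=\{w^2=4q\tilde q\}$. So the divisorial components of $\mathcal L_{\mathbb C}\setminus\mathcal U$ are of two kinds.

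* *The dual variety of $Y$, if it is a hypersurface.* It is irreducible and is not a hyperplane. At its general point, $B_\ell$ has one ordinary node. The local monodromy is a Picard–Lefschetz reflection.
* *The hyperplanes $\ell(p)=0$, for $p\in R\cap R'$.* Choose local coordinates at $p$ with $4q\tilde q=z_1z_2$. Near a general point of the hyperplane, $\ell^2-z_1z_2$ has a nondegenerate critical point near $p$, with critical value $\ell(p)^2$ times a unit. The local monodromy is the square of a reflection, hence trivial.

As $\mathcal L_{\mathbb C}$ is an affine space, the monodromy group is generated by the reflections in a single orbit of vanishing cycles, possibly empty.

The Néron–Severi group $\mathrm{NS}$ of a very general member is preserved by the monodromy. Suppose that a vanishing cycle is not orthogonal to $\mathrm{NS}$. The reflection formula puts it in $\mathrm{NS}\otimes\mathbb Q$, and hence its whole orbit lies there. Then the monodromy is trivial on $\mathrm{NS}^\perp$. By the theorem of the fixed part the period is constant, so by the Torelli theorem all members of the family are isomorphic. A K3 surface has only countably many involutions, so the smooth curves $B_\ell$ have constant moduli. This is impossible. Indeed, at a general point of a hyperplane $\ell(p)=0$ they degenerate to a nodal curve, which is stable because its dualizing sheaf is the restriction of $-K_\Sigma$.

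Hence the monodromy acts trivially on $\mathrm{NS}$. The Picard number is therefore the rank of the Picard group of the generic fiber over $\mathbb C(\mathcal L)$. Solving (2.1) for the coefficient of $x_1x_2x_3$, we see that it defines in $\mathbb G_m^3\times\mathcal L$ a variety isomorphic to $\mathbb G_m^3\times\mathbb A^6$. This has trivial class group. So the Picard group of the generic fiber is generated by $C$, $C'$ and the components of the curves $x_i=0,\infty$.

On $\bar S_\ell$ these six curves are irreducible. For instance, in the coordinates $1/x_2,1/x_3$, the curve $x_1=0$ is a conic with general linear terms, and it has no boundary component by Lemma 2.3 (2). Thus the independent classes $h_1,h_2,h_3,C,C'$ span. ∎

*Proof of Proposition 2.2.* By Theorem 1.5, we can choose $\ell$ over $k$ so that Lemma 2.3 holds and $S=S_\ell$ has Picard number five.

Let $s_i$ act as the covering involution of the projection forgetting $x_i$. It is regular on $\bar S_\ell$ and fixes $o$ and $o'$. Its differentials there are the reflections described above. So $W$ acts on $C$ by $\rho$ and on $C'$ by $\rho'$.

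Put $M=\bigoplus\mathbb Zh_i$. We have $s_1^*h_1=-h_1+2h_2+2h_3$, while $s_1^*$ fixes $h_2,h_3$, and similarly for $s_2,s_3$. As for smooth surfaces of this type [CO15], $W$ acts on the hyperbolic plane of $M$ by the reflections in the sides of the ideal triangle with vertices $h_i$. In particular, the action is faithful.

The lattice $M$ is primitive in $\mathrm{NS}(S)$. Indeed, its discriminant is $16$, so a proper overlattice would contain half of $h_i$, of $h_i+h_j$, or of $h:=h_1+h_2+h_3$. The class $h_i$ of an elliptic fiber is primitive, and the other halves have odd square. Hence $M=\{C,C'\}^\perp$.

Let $g\in\operatorname{Aut}(S,C\cup C')$. Then $g^*M=M$. After composing with an element of $W$, we have $g^*h=\sum c_ih_i$ with integers $c_i\ge0$. From $h^2=12$ we get $c_1c_2+c_2c_3+c_3c_1=3$. So $(c_i)$ is $(1,1,1)$ or a permutation of $(3,1,0)$. The latter is excluded because $h\cdot M\subset4\mathbb Z$. Thus $g^*h=h$.

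The $h_i$ are the only isotropic vectors of $M$ having intersection number $4$ with $h$. So $g$ permutes the three pencils $|h_i|$, and is induced by an automorphism of $(\mathbb P^1)^3$. By Lemma 2.3 (3), $g$ is the identity. ∎

The next lemma is a classical fact on two-generator groups of Möbius transformations.

**Lemma 2.5.** *Let $\rho:F\to\mathrm{PSL}_2(\mathbb R\cap k)$ have no fixed point in $\mathbb P^1(\mathbb C)$. Then $\rho$ extends to an admissible homomorphism $W\to\mathrm{PGL}_2(\mathbb R\cap k)$. The determinant of $\rho(g)$, for $g\in W\setminus F$, is*

1. *negative, if $\rho(a)$ or $\rho(b)$ is parabolic, or is elliptic of order greater than two;*
2. *positive, if $\rho(a)$ and $\rho(b)$ are hyperbolic with crossing axes.*

*Proof.* Lift $\rho(a),\rho(b)$ to $P,Q\in\mathrm{SL}_2$, and put
$$J_2=PQ-QP,\qquad J_1=PJ_2,\qquad J_3=J_2Q .$$
These matrices have trace zero. Their common determinant $2-\operatorname{tr}(PQP^{-1}Q^{-1})$ is nonzero, since $P,Q$ have no common eigenvector. So they define involutions, and $J_1J_2=P$, $J_2J_3=Q$ in $\mathrm{PGL}_2$.

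If the $J_i$ were dependent, some nonzero $v\in\mathfrak{sl}_2$ would be orthogonal to all three for the trace form. It would anticommute with them, and so commute with $P$ and $Q$. An eigenline of $v$ would then be a common fixed point.

Finally, $J_2$ conjugates $P$ and $Q$ to their inverses. In case (1), this is impossible for an orientation-preserving isometry of the hyperbolic plane. In case (2), it is impossible for a reflection, since crossing axes have no common perpendicular. ∎

Let $\Gamma\subset\mathrm{PSL}_2(\mathbb Z)$ be the principal congruence subgroup of level two. It is freely generated by
$$\alpha=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad \beta=\begin{pmatrix}1&0\\2&1\end{pmatrix}.$$
Let $G\subset\mathrm{PSL}_2(\mathbb R\cap k)$ be the Hecke triangle group of type $(2,m^2,\infty)$. Define a surjection $\pi:\Gamma\to G$ by sending $\alpha$ and $\beta$ to elliptic generators of orders $2$ and $m^2$.

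**Lemma 2.6.** *There are homomorphisms $\psi:F\to G$ and $\iota:F\to\mathrm{PSL}_2(\mathbb Q)$ such that:*

1. *$\psi$ is injective, and $\psi(a),\psi(b)$ are hyperbolic with crossing axes;*
2. *$\iota(a)$ is parabolic, and $\iota(F)$ has no fixed point in $\mathbb P^1(\mathbb C)$;*
3. *$\iota^{-1}(\Gamma)=H$, and $\pi\circ\iota=\psi\circ\varphi$ on $H$.*

*Proof.* We use the following standard facts (see [Be83]). A nontrivial normal subgroup of a lattice in $\mathrm{PSL}_2(\mathbb R)$ has the whole circle as its limit set. Hence it has trivial centralizer and no fixed point. Moreover, the pairs of fixed points of its hyperbolic elements are dense among pairs of points of the circle.

Put
$$A=\begin{pmatrix}1&4/m\\0&1\end{pmatrix},\qquad \Delta=\bigcap_{i\in\mathbb Z}A^{-i}\Gamma A^{i}.$$
We have $A^m=\alpha^2\in\operatorname{Ker}\pi$. So $\Delta$ has finite index in $\Gamma$, and the homomorphisms
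$$\pi_i:\Delta\to G,\qquad \pi_i(\delta)=\pi(A^i\delta A^{-i})$$
depend only on $i\in\mathbb Z/m$. Since $A$ normalizes $\Delta$, they all have the same image $G'$, a lattice.

Write $4i/m=p/d$ in lowest terms. Then $p$ is even and $d$ divides $m$, so some $\gamma\in\Gamma$ has second column $(p,d)^T$. A direct calculation gives
$$A^i\beta^{m^2}A^{-i}=1+2\Big(\frac md\Big)^2\begin{pmatrix}pd&-p^2\\ d^2&-pd\end{pmatrix}=\gamma\,\beta^{(m/d)^2}\gamma^{-1}.$$
Hence $\beta^{m^2}\in\Delta$, and $\pi_i(\beta^{m^2})=1$ exactly when $i\equiv0\pmod m$. Conjugating by powers of $A$, we find that $\pi_i(\operatorname{Ker}\pi_j)$ is a nontrivial normal subgroup of $G'$ whenever $i\ne j$.

The commutator of two nontrivial normal subgroups of $G'$ is again nontrivial. Taking iterated commutators, as is usual for subdirect products (cf. [BM09]), we see that
$$N:=\bigcap_i\pi_i\Big(\bigcap_{j\ne i}\operatorname{Ker}\pi_j\Big)$$
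is a nontrivial normal subgroup of $G'$. By construction, the image of $(\pi_i)_i:\Delta\to G^m$ contains $N^m$.

Choose hyperbolic elements of $N$ with crossing axes. Sufficiently high powers of them generate a free group, and define $\psi:F\to N$ as in (1). Next choose $D\in\Delta$ with
$$\pi_i(D)=\psi\big(\varphi(a^iba^{-i-1})\big)\qquad(0\le i<m).$$
The normal subgroup $\bigcap_i\operatorname{Ker}\pi_i$ of $\Delta$ contains $\alpha^2$, so it has no fixed point. Multiplying $D$ by one of its elements if necessary, we arrange that $D(\infty)\ne\infty$. Put $\iota(a)=A$ and $\iota(b)=DA$. Then (2) holds.

If $w\in F$ has total exponent sum $l$, then $\iota(w)\in\Delta A^l$. As $m$ is odd, $A^l\in\Gamma$ exactly when $m$ divides $l$. So $\iota^{-1}(\Gamma)=H$. Finally, $\iota(a^m)=\alpha^2$ and $\iota(a^iba^{-i-1})=A^iDA^{-i}$. Thus $\pi\circ\iota$ and $\psi\circ\varphi$ agree on the generators of $H$. ∎

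*Proof of Theorem 1.4.* Let $\tau:F\to\Gamma$ be the isomorphism $a\mapsto\alpha$, $b\mapsto\beta$, and put $\chi=\pi\circ\tau$. Extend $\iota,\psi,\tau,\chi$ to $W$ by Lemma 2.5. On $W\setminus F$, the representation $\psi$ has positive determinant, while $\iota,\tau,\chi$ have negative determinant.

Proposition 2.2 gives $(S_1,C_1,C_1')$ for the pair $(\iota,\psi)$, and $(S_2,C_2,C_2')$ for the pair $(\tau,\chi)$. In $V=S_1\times S_2$, consider the disjoint curves
$$Z=\{(z,z)\}\subset C_1\times C_2,\qquad Z_u=\{(\psi(u)z,z)\}\subset C_1'\times C_2' .$$
Let $X(u)$ be the blow-up of $V$ along $Z\cup Z_u$. All the data except the matrix $\psi(u)$ are independent of $u$. So equations for $X(u)$ can be computed from $u$ by elimination.

The unique effective canonical divisor of $X(u)$ is twice the exceptional divisor. The latter is therefore preserved by every automorphism. Its two components are $\mathbb P^2$-bundles over $\mathbb P^1$, and every morphism $\mathbb P^2\to\mathbb P^1$ is constant. So automorphisms permute the fibers of $X(u)\to V$, and descend to $V$. Thus
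$$\operatorname{Aut}(X(u))=\operatorname{Aut}(V,Z\cup Z_u).$$

A holomorphic $2$-form on $V$ has square zero exactly when it comes from one factor. Considering the kernels of these forms, we see that an automorphism of $V$ permutes the two projections.

An element of $\operatorname{Aut}(V,Z\cup Z_u)$ which exchanged the projections would identify $(S_1,C_1\cup C_1')$ with $(S_2,C_2\cup C_2')$. Then $\chi(W)$ would be conjugate to $\iota(W)$ or to $\psi(W)$. Now $\chi(W)$ contains an element of order $m^2\ge9$. There is no such element in $\iota(W)\subset\mathrm{PGL}_2(\mathbb Q)$. Nor is there one in $\psi(W)$, which has a torsion-free subgroup of index at most two.

So every element of $\operatorname{Aut}(V,Z\cup Z_u)$ is a pair $(g_1,g_2)$ with $g_i$ preserving $C_i\cup C_i'$. By Proposition 2.2,
$$\operatorname{Aut}(X(u))=\big\{(g_1,g_2)\in W^2\ \big|\ \iota(g_1)=\tau(g_2),\ \ \psi(g_1)=\psi(u)\chi(g_2)\psi(u)^{-1}\big\}.$$
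Comparing signs of determinants, the second equation gives $g_2\in F$, and then the first gives $g_1\in F$.

By Lemma 2.6 (3), the first equation now says that $g_1\in H$ and $g_2=\tau^{-1}\iota(g_1)$. It follows that $\chi(g_2)=\psi(\varphi(g_1))$. Since $\psi$ is injective on $F$, the second equation becomes $g_1=u\varphi(g_1)u^{-1}$. Hence $(g_1,g_2)\mapsto g_1$ is an isomorphism onto $H_u$. ∎

## 3. Proof of Theorem 1.1

In this section, we choose $\varphi$ so that the groups $H_u$ follow the computations of a counter machine.

A word in $F$ is *positive* if it involves no inverse letters; the empty word is allowed. Given positive words $y_i$ ($i\in\mathbb Z/m$), there is a unique map $T:\mathbb Z/m\times F\to F$ with
$$T(i,a)=1,\qquad T(i,b)=y_i,\qquad T(i,ww')=T(i,w)\,T(i+\sigma(w),w').$$
Then $\varphi(w)=T(0,w)$ defines a homomorphism $H\to F$ with $\varphi(a^m)=1$. The formula
$$(i,u)\cdot w=\big(i+\sigma(w),\ w^{-1}u\,T(i,w)\big)$$
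defines a right action of $F$ on $\mathbb Z/m\times F$. The stabilizer of $(0,u)$ is $H_u$.

For $v=(i,u)$ with $u\ne1$, the *successor* of $v$ is $v\cdot x$, where $x$ is the first letter of the reduced word $u$. If $u$ is positive, this deletes the first letter, appends $y_i$ if that letter was $b$, and increases $i$ by one. The *trajectory* of $v$ is the set consisting of $v$ and its iterated successors. We call $(i,u)$ *short* if $|u|\le\max_j|y_j|$. There are finitely many short points.

**Lemma 3.1.** *Let $u$ be positive, and assume that the trajectory of $v=(0,u)$ meets the trajectory of no short point. Then $H_u$ is trivial if the trajectory of $v$ is infinite, and infinite cyclic if it is finite.*

*Proof.* Let $v'=(i,u')$ be a point which is not short, and let $x\in\{a^{\pm1},b^{\pm1}\}$ differ from the first letter of $u'$. Then $x^{-1}u'$ is reduced, and $T(i,x)$ is too short to cancel all of $u'$. Hence:

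$(*)$ the word of $v'\cdot x$ begins with $x^{-1}$, so the successor of $v'\cdot x$ is $v'$.

Let $O$ be the set of points whose trajectory meets that of $v$. It contains no short point. By $(*)$ it is stable under $F$, so it is the orbit of $v$. Thus $H_u$ is the fundamental group of the Schreier graph of $O$.

Consider a nontrivial closed path in this graph whose label $x_1\cdots x_l$ is cyclically reduced. Write its vertices as $v_j=v_{j-1}\cdot x_j$, with indices modulo $l$. Call $j$ *forward* if the word of $v_j$ begins with $x_{j+1}$. If $j$ is not forward, then by $(*)$ the word of $v_{j+1}$ begins with $x_{j+1}^{-1}\ne x_{j+2}$. So $j+1$ is not forward either. Therefore all indices are forward or none is. In both cases the path follows a periodic trajectory, in one direction or the other.

All trajectories in $O$ merge with that of $v$. If the latter is infinite, there is no periodic trajectory in $O$, and the graph is a tree. If it is finite, there is exactly one periodic trajectory. Its edges have positive labels, so it is an embedded circle, and it is the only cycle of the graph. ∎

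We use counter machines with registers $c_1,\dots,c_t\in\mathbb N$ and finitely many instructions. Each instruction $I$ refers to one register $r(I)$, and is of one of two types.

* An *increment* adds one to the register and passes to an instruction $I^+$.
* A *test* passes to an instruction $I^0$ if the register is zero. Otherwise it subtracts one and passes to an instruction $I^+$.

There is such a machine which never refers to the first register, and whose run from $(n,n,0,\dots,0)$ is eventually periodic if $n\in\Omega$ and has unbounded registers if $n\notin\Omega$. Indeed, start with a machine which takes its input in the second register and halts exactly on $\Omega$ ([Mi67]). Increment a new register after each of its steps, and replace halting by a test of an unused register which passes to itself.

**Lemma 3.2.** *There are an odd integer $m$, positive words $y_i$, and a computable sequence of positive words $u_n$ such that:*

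1. *the trajectory of $(0,u_n)$ is finite if and only if $n\in\Omega$;*
2. *these trajectories are pairwise disjoint.*

*Proof.* We first simulate the machine by a queue with a state $s\in\mathbb Z/3$. The symbols are the triples $[I,r,e]$, where $I$ is an instruction, $r$ is a register and $e\in\{1,2,3\}$.

Each symbol $x$ has a weight $\operatorname{wt}(x)$. For a test $I$, the symbol $[I,r(I),1]$ has weight $1$ and $[I,r(I),3]$ has weight $2$. All other symbols have weight $3$. In one step, the queue removes its first symbol $x$, appends a string $P(s,x)$, and adds $\operatorname{wt}(x)$ to $s$. The strings are as follows.

* If $I$ is an increment, $[I,r,1]$ produces $[I^+,r,1]$, in three copies if $r=r(I)$.
* If $I$ is a test, $[I,r,1]$ produces $[I,r,2]$, except that it produces nothing when $r=r(I)$ and $s\ne0$.
* If $I$ is a test, $[I,r,2]$ produces $[I^+,r,1]$ when $s=0$, and $[I,r,3]$ otherwise.
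* If $I$ is a test, $[I,r,3]$ produces $[I^0,r,1]$.

All other symbols produce nothing. We represent the configuration $(I;c_1,\dots,c_t)$ by the state $0$ and the string
$$[I,1,1]^{3^{c_1}}\cdots[I,t,1]^{3^{c_t}}.$$

For an increment, one pass through the string gives the next configuration. For a test with $c_{r(I)}>0$, the first pass divides the length of the tested block by three and ends in state $0$. The second pass gives the next configuration. For a test with $c_{r(I)}=0$, the first pass keeps the single tested symbol and ends in state $1$. The second pass produces the symbols $[I,r,3]$. The third pass restores state $0$ and gives the next configuration.

We now encode the queue in $F$. Number the symbols $x_0,\dots,x_{\mu-1}$, adding an unused one if necessary so that $\mu\ge3$ is odd. Put $m=3\mu$, and define the *code* of $x_j$ by
$$\overline{x_j}=a^j\,b\,a^{\mu\operatorname{wt}(x_j)-j-1}.$$
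Extend the code multiplicatively to strings, and put
$$y_{\mu s+j}=\overline{P(s,x_j)}\qquad(0\le s<3,\ 0\le j<\mu).$$
For any string $U$, taking $\mu\operatorname{wt}(x)$ successors sends
$$\big(\mu s,\ \overline{xU}\big)\quad\text{to}\quad\big(\mu(s+\operatorname{wt}(x)),\ \overline{U\,P(s,x)}\big).$$
So the successor map simulates the queue. Let $u_n$ be the code of the initial configuration with registers $(n,n,0,\dots,0)$. Then (1) follows from our choice of machine.

For (2), let $(i,u)$ be a point with $u$ positive. To an occurrence of $b$ in $u$ preceded by $l$ letters, attach the symbol $x_j$ with $j\equiv i+l\pmod\mu$. Count the occurrences whose symbol has the form $[I,1,e]$. Along the trajectory of $(0,u_n)$, each such symbol produces exactly one such symbol, and no other symbol produces any. So the count is constantly $3^n$, and distinct trajectories are disjoint. ∎

*Proof of Theorem 1.1.* Take the data of Lemma 3.2. By its assertion (2), the trajectory of a short point meets the trajectory of $(0,u_n)$ for at most one $n$. So Lemma 3.1 applies to all but finitely many $n$. For these $n$, the group $H_{u_n}$ is infinite cyclic if $n\in\Omega$, and trivial otherwise.

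Both $\Omega$ and its complement are infinite. We may therefore replace each of the finitely many exceptional words $u_n$ by a non-exceptional $u_{n'}$, where $n'\in\Omega$ if and only if $n\in\Omega$. The sequence remains computable. Put $X_n=X(u_n)$. By Theorem 1.4, $\operatorname{Aut}(X_n)$ is as stated.

It remains to check the entropy when $n\in\Omega$. Some power of a generator of $H_{u_n}$ is conjugate in $F$ to the word read during one period of the machine. This word is a nonempty product of codes. So it contains the letter $b$, and at least twice as many letters $a$ as letters $b$. In particular, it is not conjugate to a power of $a$, $b$ or $ab$.

These three elements generate the stabilizers in $F$ of the vertices of the ideal triangle in the proof of Proposition 2.2. Hence the generator acts on the hyperbolic plane of $M\subset\mathrm{NS}(S_1)$ as a hyperbolic isometry. It therefore has an eigenvalue greater than one on $H^2(X_n,\mathbb R)$, and has positive entropy by Yomdin's theorem [Yo87]. ∎

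## 4. Proof of Corollary 1.2

We raise the dimension by taking a product, as in [Og20, Section 4]. Let $B$ be a point if $d=4$. If $d>4$, let $B$ be a fixed smooth projective variety of dimension $d-4$ with ample canonical class and trivial automorphism group. A general hypersurface of large degree will do.

**Lemma 4.1.** $\operatorname{Aut}(X_n\times B)=\operatorname{Aut}(X_n)\times\{\mathrm{id}_B\}$.

*Proof.* Every plurigenus of $X_n$ equals one. So a sufficiently high pluricanonical map of $X_n\times B$ is the projection to $B$. Any automorphism thus induces an automorphism of $B$, which must be the identity. It is therefore given by a morphism from $B$ to the automorphism scheme of $X_n$. This scheme is discrete by Theorem 1.1, so the morphism is constant. ∎

The varieties $X_n\times B$ form a computable sequence of smooth projective varieties of dimension $d$. By Theorem 1.1 and Lemma 4.1, an algorithm for any of the three properties in Corollary 1.2 would decide membership in $\Omega$. Since $\Omega$ is not recursive, there is no such algorithm. ∎
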